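\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Spectral self-similar measures on the line]{A characterization of the spectral homogeneous self-similar measures on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the self-similar measures on $\R$ with a common contraction ratio that have an orthonormal basis of exponentials. For arbitrary real digits, spectrality forces the ratio to be the reciprocal of an integer and the digits to be commensurable, as conjectured by \L aba and Wang. For integer data, spectrality is equivalent to a decidable finite-state generalization of the Hadamard triple condition. This criterion contains the product-form theorems of Dutkay--Jorgensen and An--Lai. It also yields a spectral measure with $210$ digits that is not of product form, which disproves the modified \L aba--Wang conjecture of An, He and Lai.
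\end{abstract}
\maketitle

\section{Introduction}

Write $e(t)=\exp(2\pi\mathrm i t)$. A probability measure $\mu$ on $\R$ is \emph{spectral}, with \emph{spectrum} $\Lambda$, if the functions $e(\lambda x)$, $\lambda\in\Lambda$, form an orthonormal basis of $L^2(\mu)$. A finite set is spectral if its uniform measure is.

Let $0<|\rho|<1$, and let $D\subset\R$ be finite with $n=\#D\ge2$. Let $\omega_1,\omega_2,\dots$ be independent random digits, each equal to $d\in D$ with probability $\pi_d>0$. The law $\mu$ of
\[
X=\sum_{j\ge1}\rho^j\omega_j
\]
is the self-similar measure of the maps $x\mapsto\rho(x+d)$ with weights $\pi_d$. Replacing $D$ by an affine image $\alpha D+\beta$, $\alpha\neq0$, does not affect spectrality. When $\rho=1/N$ and the weights are equal, we write $\mu=\mu_{N,D}$ and
\[
D_k=D+ND+\dots+N^{k-1}D .
\]
For an integer $N$ and finite sets $A,L\subset\Z$ of the same size, $(N,A,L)$ is a \emph{Hadamard triple} if the matrix $(e(al/N))_{a\in A,\,l\in L}$ has orthogonal columns.

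\subsection{Previous results}

\subsubsection*{Sufficient conditions}
Following the first examples of Jorgensen and Pedersen \cite{JP}, \L aba and Wang \cite{LW} proved that $\mu_{N,D}$ is spectral if there is a Hadamard triple $(N,D,L)$. Dutkay and Jorgensen \cite{DJ} proved spectrality when
\begin{equation}\label{eq:DJ}
N=a^s,\qquad D=\bigoplus_{i=0}^{s-1}a^{n_is+i}C_i,\qquad\text{each $(a,C_i,L_i)$ is a Hadamard triple},
\end{equation}
and $\gcd C_0=1$. The most general sufficient condition known to us is due to An and Lai \cite{AL}. Say that $D$ is of \emph{product form in base $N$} if
\begin{equation}\label{eq:PF}
D=\bigcup_{a\in A}(a+NB_a),
\end{equation}
where $(N,A,L_1)$, $(N,B_a,L_2)$ and $(N,A\oplus B_a,L_1\oplus L_2)$ are Hadamard triples for all $a\in A$. An and Lai proved that $\mu_{N,D}$ is then spectral. They also treat product forms with several stages, which they reduce to \eqref{eq:PF} by passing from $(N,D)$ to $(N^k,D_k)$.

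\subsubsection*{Necessary conditions}
\L aba and Wang \cite[Conjecture 3.1]{LW} conjectured that if $\mu$ is spectral, then the weights are equal, $1/\rho$ is an integer $N$, the set $D$ is an affine image of a set of integers, and that set tiles $\Z/N\Z$. The tiling assertion was disproved in \cite{DJ}. Deng and Chen \cite{DC} proved that the weights are equal. Integrality of $1/\rho$ is known in the following cases:
\begin{itemize}
\item two digits (Dai \cite{Dai}) and consecutive digits (Dai, He and Lau \cite{DHLau});
\item digit sets whose Fourier transform has all its real zeros in a lattice (An and Wang \cite{AW});
\item integer digit sets (Lu \cite{Lu}, 2026).
\end{itemize}
An, He and Lai \cite{AHL} classified the spectral measures with at most four real digits. Liu, Wang and Zheng \cite{LWZ} did so for integer digit sets $\{0,\dots,a-1\}\oplus b\{0,\dots,c-1\}$.

No general characterization was known. One was proposed in \cite{AHL} as the \emph{modified \L aba--Wang conjecture}: if $\mu_{N,D}$ is spectral, then for some $k$ a multiple of $D_k$ is of product form in base $N^k$.

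\subsection{New results}

The first theorem proves all the remaining assertions of the original conjecture.

\begin{mainthm}\label{thm:A}
Let $0<|\rho|<1$, let $D\subset\R$ be finite with $\#D\ge2$, and let the weights be positive. If $\mu$ is spectral, then $1/\rho\in\Z$, the set $D$ is an affine image of a set of integers, and the weights are equal.
\end{mainthm}

As noted above, the last conclusion is due to Deng and Chen. By Theorem \ref{thm:A}, it remains to study $\mu_{N,D}$ when
\begin{equation}\label{eq:norm}
N\in\Z,\qquad |N|\ge2,\qquad D\subset\Z,\qquad \gcd(D-D)=1 .
\end{equation}
For $k\ge0$ and $\lambda\in\R$, let $e_\lambda^{[k]}$ be the function $e(\lambda\sum_{j\le k}N^{-j}\omega_j)$ of $(\omega_1,\dots,\omega_k)\in D^k$. It depends only on $\lambda$ modulo $N^k$. For $S\subset\R$ put
\[
V_k(S)=\operatorname{span}\{e^{[k]}_\lambda:\lambda\in S\}\subset\C^{D^k}.
\]
Direct sums of subspaces are always orthogonal in this paper.

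\begin{definition}\label{def:system}
Fix $K\ge0$. A \emph{state} is a nonempty set $A\subset\Z$ with $A+N^K\Z=A$. It \emph{splits into} the states $(A_l)_{l\in L}$, where $L\subset\{0,\dots,|N|-1\}$, if
\begin{align}
A&=\bigcup_{l\in L}(l+NA_l)+N^K\Z,\tag{S1}\label{S1}\\
V_K(A)\otimes\C^D&=\bigoplus_{l\in L}V_{K+1}(l+NA_l).\tag{S2}\label{S2}
\end{align}
A \emph{Hadamard system of depth $K$} is a family $\F$ of states such that every member of $\F$ splits into members of $\F$, and
\begin{equation}\tag{S3}\label{S3}
\C^{D^K}=\bigoplus_{i=1}^sV_K(t_i+A^{i})\qquad\text{for some $t_1,\dots,t_s\in\R$ and $A^1,\dots,A^s\in\F$.}
\end{equation}
\end{definition}

There are fewer than $2^{|N|^K}$ states. For $K=0$ the only state is $\Z$, and a Hadamard system amounts to a Hadamard triple $(N,D,L)$.

\begin{mainthm}\label{thm:B}
Assume \eqref{eq:norm}. There is an integer $K_0$, computable from $N$ and $D$, such that the following are equivalent.
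\begin{enumerate}
\item[(i)] $\mu_{N,D}$ is spectral.
\item[(ii)] There is a Hadamard system of depth $K_0$.
\item[(iii)] There is a Hadamard system of some depth.
\end{enumerate}
These conditions are decidable. They hold if, for a single $k\ge K_0+2^{|N|^{K_0}}$, the set $D_k$ has $n^k$ elements and is spectral.
\end{mainthm}

Normalizing $D$ by an affine map gives the following sufficient condition. It contains the theorems of Dutkay--Jorgensen and An--Lai (Remark \ref{rem:contains}).

\begin{corollary}\label{cor:finite}
Let $N\in\Z$, $|N|\ge2$ and $D\subset\Z$. If $D_k$ has $n^k$ elements and is spectral for infinitely many $k$, then $\mu_{N,D}$ is spectral.
\end{corollary}

For prime power bases the answer is explicit.

\begin{corollary}\label{cor:pp}
Assume \eqref{eq:norm}, and let $|N|=p^\alpha$ with $p$ prime. Let $I$ be the set of integers $a\ge1$ with $\sum_{d\in D}e(d/p^a)=0$, and let $c$ be the number of residue classes modulo $\alpha$ that meet $I$. Then $\mu_{N,D}$ is spectral if and only if $\#D=p^c$.
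\end{corollary}

For general bases, product forms do not suffice.

\begin{mainthm}\label{thm:C}
Let $N=210^2$. There is an explicit set $D$ of $210$ integers such that $\mu_{N,D}$ is spectral, but for no $k\ge1$ is any affine image of $D_k$ of product form in base $N^k$. In particular, the modified \L aba--Wang conjecture is false.
\end{mainthm}

The proofs are self-contained. Theorem \ref{thm:A} and the necessity in Theorem \ref{thm:B} rest on one observation: multiplication by a function of a single digit can couple two basis exponentials only if that digit is the sole cause of their orthogonality. We do not treat systems with unequal contraction ratios, and we do not claim that the decision procedure is efficient.

\section{The digit space}

In this section $\rho$, $D$ and the weights are arbitrary. Let $H=H_\infty=L^2(D^{\mathbb N})$, with the product measure. For $0\le r\le k\le\infty$, let $H_{(r,k]}$ be the subspace of functions of the digits $\omega_j$ with $r<j\le k$. Put $H_k=H_{(0,k]}$ and $H_{>r}=H_{(r,\infty]}$, so that $H_k=H_r\otimes H_{(r,k]}$. We identify $L^2(\mu)$ with the subspace of $H$ consisting of the functions of $X$. Put
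\[
m(t)=\sum_{d\in D}\pi_de(dt),\qquad v_j(\lambda)=e(\lambda\rho^j\omega_j),\qquad e^{[k]}_\lambda=\prod_{j\le k}v_j(\lambda),\qquad e_\lambda=e_\lambda^{[\infty]}=e(\lambda X).
\]
Then $\widehat\mu(\xi):=\int e(\xi x)\,d\mu(x)=\prod_{j\ge1}m(\rho^j\xi)$, and
\[
\ip{e^{[k]}_\lambda}{e^{[k]}_{\lambda'}}=\prod_{j\le k}\ip{v_j(\lambda)}{v_j(\lambda')}=\prod_{j\le k}m(\rho^j(\lambda-\lambda')).
\]
Since $\sum_j|1-m(\rho^j\xi)|<\infty$, these products and their subproducts vanish only if a factor vanishes. We say that $\lambda$ and $\lambda'$ are \emph{orthogonal at $j$} if $m(\rho^j(\lambda-\lambda'))=0$.

Suppose that $(e^{[k]}_\lambda)_{\lambda\in\Lambda}$ is orthonormal, and let $j\le k$. Call $\lambda,\lambda'\in\Lambda$ \emph{$j$-neighbours} if they are orthogonal at $j$ and at no other index $\le k$. Two distinct elements that are not $j$-neighbours are orthogonal at some index $h\le k$ with $h\ne j$. By independence, for every function $u$ of $\omega_j$,
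\begin{equation}\label{eq:nb}
\ip{ue^{[k]}_\lambda}{e^{[k]}_{\lambda'}}=0\quad\text{unless $\lambda'=\lambda$ or $\lambda'$ is a $j$-neighbour of $\lambda$.}
\end{equation}
If $u$ has mean zero, the inner product also vanishes for $\lambda'=\lambda$.

The next lemma is essentially the uniformity theorem of \cite{DC}. We include a short proof.

\begin{lemma}\label{lem:full}
If $\Lambda$ is a spectrum of $\mu$, then $(e_\lambda)_{\lambda\in\Lambda}$ is an orthonormal basis of all of $H$, and the weights are equal.
\end{lemma}

\begin{proof}
Translate $\Lambda$ and $D$ so that $0\in\Lambda$ and the digits have mean zero. Let $E$ be the orthogonal projection of $H$ onto $L^2(\mu)$. By \eqref{eq:nb}, the expansion of $E\omega_j$ involves only $j$-neighbours of $0$. Hence the vectors $E\omega_j$ are mutually orthogonal. As $EX=X$,
\[
\sum_j\rho^{2j}\|\omega_j\|^2=\|X\|^2=\sum_j\rho^{2j}\|E\omega_j\|^2 .
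\]
Thus $E\omega_j=\omega_j$ for all $j$. So every digit is almost surely a function of $X$, and $L^2(\mu)=H$. Parseval's identity for the indicator of $\{\omega_1=d\}$ now reads $\pi_d=\pi_d^2\sum_{\lambda}|\widehat\mu(\rho\lambda)|^2$. Therefore $\pi_d$ does not depend on $d$.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}

Let $\Lambda\ni0$ be a spectrum of $\mu$, and translate $D$ so that the digits have mean zero. Put $\sigma=\|\omega_1\|>0$. By Lemma \ref{lem:full} and \eqref{eq:nb},
\[
P_j(\lambda)=\sigma^{-2}|\ip{\omega_j}{e_\lambda}|^2
\]
is a probability distribution on $\Lambda$, supported on the $j$-neighbours of $0$. Call a sequence of sets $B_j\subset\Lambda$ \emph{negligible} if $P_j(B_j)\to0$ as $j\to\infty$. A single set is regarded as a constant sequence.

\begin{proposition}\label{prop:key}
For each $i\ge1$, the set $\{\lambda\in\Lambda:\rho^i\lambda(D-D)\not\subset\Z\}$ is negligible.
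\end{proposition}

\begin{proof}
\emph{Step 1. For fixed $f\in\Lambda\setminus\{0\}$, the sets $B_j=\{\lambda:\lambda\text{ is orthogonal to $f$ at $j$}\}$ are negligible.}

Put $u_j=(v_j(f)-1)/(2\pi\mathrm i\rho^jf)$. Then $\|u_j-\omega_j\|\to0$. If $\lambda\in B_j$ and $P_j(\lambda)>0$, then $\lambda$ is orthogonal at $j$ to both $0$ and $f$, so $\ip{u_j}{e_\lambda}=0$. Bessel's inequality gives $P_j(B_j)\le\sigma^{-2}\|\omega_j-u_j\|^2\to0$.

\smallskip
\emph{Step 2. For fixed $h\ge1$ and $\eta>0$, the set $\{\lambda:|m(\rho^h\lambda)|^2\le1-\eta\}$ is negligible.}

Let $w$ be a mean-zero function of $\omega_h$, and let $\varepsilon>0$. By \eqref{eq:nb} and Lemma \ref{lem:full}, there are a finite set $F$ of $h$-neighbours of $0$ and a vector $w'=\sum_{f\in F}c_fe_f$ with $\|w-w'\|<\varepsilon$. For $j>h$, let $G_j$ be the set of $j$-neighbours of $0$ that are not orthogonal at $j$ to any $f\in F$. By Step 1, $P_j(G_j)\to1$. The set $G_j$ is disjoint from $F$, so \eqref{eq:nb} gives $\ip{\omega_jw'}{e_\lambda}=0$ for $\lambda\in G_j$. Hence
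\[
\sum_{\lambda\in G_j}|\ip{\omega_jw}{e_\lambda}|^2\le\|\omega_j(w-w')\|^2\le\varepsilon^2\max_{d\in D}d^2 .
\]
Both $\ip{\omega_jw}{e_\lambda}$ and $\ip{\omega_j}{e_\lambda}$ factor over the digits. They differ only in the $h$-th factor, which is $\ip{w}{v_h(\lambda)}$ in the first and has modulus at most $1$ in the second. Thus
\[
|\ip{\omega_jw}{e_\lambda}|^2\ge\sigma^2|\ip{w}{v_h(\lambda)}|^2P_j(\lambda).
\]
Since $\varepsilon$ was arbitrary and $|\ip w{v_h(\lambda)}|\le\|w\|$, we get $\sum_\lambda|\ip{w}{v_h(\lambda)}|^2P_j(\lambda)\to0$. Summing over an orthonormal basis of the mean-zero functions of $\omega_h$ gives
\[
\sum_\lambda\bigl(1-|m(\rho^h\lambda)|^2\bigr)P_j(\lambda)\to0 ,
\]
which proves Step 2.

\smallskip
\emph{Step 3. If $f$ is an $i$-neighbour of $0$, the set of $\lambda$ that are not orthogonal to $f$ at $i$ is negligible.}

Given $\varepsilon>0$, choose $J>i$ so large that $g_j=\prod_{h>J,\,h\ne j}v_h(f)$ satisfies $\sup|1-g_j|\le\varepsilon$ for all $j>J$. Let $j>J$ and $P_j(\lambda)>0$. Then $\lambda\ne f$, so $\lambda$ is orthogonal to $f$ at some index $h$. We bound the probability of each possibility with $h\ne i$.
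\begin{itemize}
\item The case $h=j$ is negligible by Step 1.
\item Let $h\le J$ and $h\ne i$. Then $m(\rho^hf)\ne0$. Bessel's inequality for the function $1$ and the orthonormal pair $v_h(\lambda),v_h(f)$ gives $|m(\rho^h\lambda)|^2\le1-|m(\rho^hf)|^2$. These finitely many cases are negligible by Step 2.
\item If $h>J$ and $h\ne j$, then $\ip{\omega_jg_j}{e_\lambda}=0$. By Bessel's inequality, the set of all $\lambda$ admitting such an $h$ has $P_j$-mass at most $\sigma^{-2}\|\omega_j(1-g_j)\|^2\le\varepsilon^2$.
\end{itemize}
As $\varepsilon$ was arbitrary, Step 3 follows.

\smallskip
\emph{Step 4.} The vectors $v_i(f)$, with $f$ an $i$-neighbour of $0$, span the mean-zero functions of $\omega_i$. Indeed, by \eqref{eq:nb}, a mean-zero function of $\omega_i$ orthogonal to all of them is orthogonal to every $e_\lambda$, $\lambda\in\Lambda$, and so vanishes. Apply Step 3 to finitely many $f$ for which the $v_i(f)$ span. Outside a negligible set, $v_i(\lambda)$ is then orthogonal to all mean-zero functions, so it is constant. This says that $\rho^i\lambda(D-D)\subset\Z$.
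\end{proof}

Apply the proposition with $i=1$ and $i=2$. Since $P_j(0)=0$, there is $\lambda\ne0$ with
\[
\rho\lambda(D-D)\subset\Z\qquad\text{and}\qquad\rho^2\lambda(D-D)\subset\Z .
\]
Hence $D$ is an affine image of a set of integers, and $\rho$ is rational.

Rescale so that $D-D$ generates $\Z$. Then $|m|$ has period $1$, equals $1$ only on $\Z$, and has finitely many zeros modulo $1$. Write $\rho=q/p$ in lowest terms with $q\ge1$, and suppose for a contradiction that $q\ge2$. The rest of the argument adapts the Fourier decay method of Dai \cite{Dai}, also used in \cite{AW,Lu}.

\begin{lemma}\label{lem:decay}
If $q\ge2$, there is $\beta>0$ such that $|\widehat\mu(\xi)|^2=O((\log|\xi|)^{-\beta})$ as $|\xi|\to\infty$.
\end{lemma}

\begin{proof}
Put $b=p/q$, and write $\xi=b^Ty$ with $1\le|y|<|b|$. Then $|\widehat\mu(\xi)|\le\prod_{0\le t<T}|m(b^ty)|$. Let $n_t\ne0$ be an integer nearest to $b^ty$, and call $t$ \emph{good} if $|b^ty-n_t|\ge1/(2|p|)$. There is a constant $\tau<1$ with $|m(b^ty)|\le\tau$ for good $t$.

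If neither $t$ nor $t+1$ is good, then $|qn_{t+1}-pn_t|<1$, so $qn_{t+1}=pn_t$. Thus if none of $t,\dots,t+s$ is good, then $q^s\mid n_t$, and so $q^s\le2|b|^{t+1}$. Hence there is an integer $a\ge2$, depending only on $\rho$, such that every interval $[t,at)$ with $t\ge1$ an integer contains a good index. It follows that $|\widehat\mu(\xi)|\le\tau^{\lfloor\log_aT\rfloor}$.
\end{proof}

Let $\Lambda'=\Lambda\cap\rho^{-1}\Z$. By Proposition \ref{prop:key}, $P_j(\Lambda')\to1$. Let $M$ be a common denominator of the rational zeros of $m$, and put $C=Mq$. We claim that
\begin{equation}\label{eq:gap}
\lambda,\lambda'\in\Lambda'\text{ orthogonal at }h\quad\Longrightarrow\quad C|\lambda-\lambda'|\ge|p|^h .
\end{equation}
Indeed, $y=q(\lambda-\lambda')$ is a nonzero integer and $q^{h-1}y/p^h$ is a rational zero of $m$. So $p^h$ divides $My$.

Since $|p||\rho|=q>1$, we can fix $\theta>1$ with $|p||\rho|^\theta>1$. For real $u\ge j$ put
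\[
B(u)=\{\lambda\in\Lambda':|p|^u\le C|\lambda|<|p|^{\theta u}\},\qquad k=\lfloor\theta u\rfloor+1 .
\]
By \eqref{eq:gap}, two distinct elements of $B(u)$ are orthogonal at an index $\le k$. So $(e_\lambda^{[k]})_{\lambda\in B(u)}$ is orthonormal. For $\lambda\in B(u)$ we also have
\[
|\ip{\omega_j}{e_\lambda}|=|\ip{\omega_j}{e^{[k]}_\lambda}|\,|\widehat\mu(\rho^k\lambda)|,\qquad|\rho^k\lambda|\ge C^{-1}|\rho|\,(|p||\rho|^\theta)^u .
\]
Bessel's inequality and Lemma \ref{lem:decay} give $P_j(B(u))=O(u^{-\beta})$, uniformly in $j\le u$. By \eqref{eq:gap}, every $j$-neighbour of $0$ in $\Lambda'$ lies in some $B(\theta^tj)$, $t=0,1,2,\dots$. Therefore
\[
P_j(\Lambda')=O\Bigl(\sum_{t\ge0}(\theta^tj)^{-\beta}\Bigr)\longrightarrow0 ,
\]
a contradiction. So $q=1$. Together with Lemma \ref{lem:full}, this proves Theorem \ref{thm:A}. \qed

\section{Proof of Theorem \ref{thm:B}}

In this section \eqref{eq:norm} holds, $\rho=1/N$, and the weights are equal. For $k\le\infty$, call $\Lambda$ a \emph{$k$-spectrum} if $(e_\lambda^{[k]})_{\lambda\in\Lambda}$ is an orthonormal basis of $H_k$. By Lemma \ref{lem:full}, the $\infty$-spectra are exactly the spectra of $\mu$. If $D_k$ has $n^k$ elements and spectrum $\Gamma$, then $N^k\Gamma$ is a $k$-spectrum.

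For $B\subset\Z$, $t\in\R$ and $r,h\ge0$, we have
\[
V_{r+h}(t+N^rB)=e_t^{[r+h]}\cdot\{u(\omega_{r+1},\dots,\omega_{r+h}):u\in V_h(B)\}.
\]
So for any fixed $t$ and $r$, condition \eqref{S2} is equivalent to
\begin{equation}\label{eq:S2r}
V_{r+K}(t+N^rA)\otimes\C^D=\bigoplus_{l\in L}V_{r+K+1}(t+N^rl+N^{r+1}A_l).
\end{equation}

\subsection{Spectra are local}

Let $\Theta\subset\R/\Z$ be the finite set of zeros of $m$, and let $\Theta^*=\{\theta\in\Theta:N\theta\notin\Theta\}$. Let $\kappa$ be the least positive integer such that
\begin{equation}\label{eq:kappa}
N^\kappa(\theta'-\theta'')\notin\Theta^*\qquad\text{for all }\theta',\theta''\in\Theta\cup\{0\},
\end{equation}
and put $K_0=\kappa+1$.

To see that $\kappa$ exists, fix $\theta'$ and $\theta''$. If $\theta'-\theta''$ is irrational, the points $N^h(\theta'-\theta'')$ are distinct, so they avoid $\Theta$ for large $h$. If it is rational, then for large $h$ the denominator of $\theta=N^h(\theta'-\theta'')$ is coprime to $N$. In that case $e(N\theta)$ is a Galois conjugate of $e(\theta)$, so $\theta\notin\Theta^*$.

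\begin{lemma}\label{lem:local}
Let $\Lambda$ be a $k$-spectrum, where $k\le\infty$.
\begin{enumerate}
\item[(a)] If $\lambda,\lambda'$ are $j$-neighbours and $j\ge\kappa+2$, then $\lambda-\lambda'\in N^{j-\kappa}\Z$.
\item[(b)] Let $\Gamma=\Lambda\cap(t+N^r\Z)$, where $r\geq0$ is finite and $r+K_0\le k$. The closed span of the $e_\lambda^{[k]}$, $\lambda\in\Gamma$, is $V_{r+K_0}(\Gamma)\otimes H_{(r+K_0,k]}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $i=j-\kappa\ge2$, and let $f$ be an $i$-neighbour of $\lambda$. Since $f$ and $\lambda$ are orthogonal at $i$ but not at $i-1$,
\[
N^\kappa\Bigl(\frac{f-\lambda'}{N^j}-\frac{\lambda-\lambda'}{N^j}\Bigr)=\frac{f-\lambda}{N^i}\in\Theta^* .
\]
As $(\lambda-\lambda')/N^j\in\Theta$, condition \eqref{eq:kappa} shows that $(f-\lambda')/N^j\notin\Theta\cup\{0\}$. So $f$ is neither $\lambda'$ nor a $j$-neighbour of $\lambda'$. With $u=v_j(\lambda'-\lambda)$, \eqref{eq:nb} gives $\ip{ue_f^{[k]}}{e_{\lambda'}^{[k]}}=0$.

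Let $w$ be a mean-zero function of $\omega_i$. By \eqref{eq:nb}, $we^{[k]}_\lambda$ lies in the closed span of the $e_f^{[k]}$ just considered. Therefore
\[
0=\ip{uwe_\lambda^{[k]}}{e_{\lambda'}^{[k]}}=\ip{w}{v_i(\lambda'-\lambda)}\prod_{h\le k,\ h\ne i,j}m\bigl((\lambda-\lambda')/N^h\bigr).
\]
The product is nonzero because $\lambda,\lambda'$ are $j$-neighbours. So $v_i(\lambda'-\lambda)$ is orthogonal to every such $w$, and is constant. Since $\gcd(D-D)=1$, this gives $\lambda-\lambda'\in N^i\Z$.

(b) The span is clearly contained in the stated space. By (a) and \eqref{eq:nb}, it is invariant under multiplication by any function of $\omega_j$ with $r+K_0<j\le k$. Multiplying $e_\lambda^{[k]}$ by the functions $\overline{v_j(\lambda)}$, and passing to the limit if $k=\infty$, shows that it contains $e_\lambda^{[r+K_0]}$ for $\lambda\in\Gamma$. By invariance it then contains $e_\lambda^{[r+K_0]}\otimes H_{(r+K_0,k]}$.
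\end{proof}

\subsection{From spectra to Hadamard systems}

\begin{proposition}\label{prop:nec}
If there is a $k$-spectrum for some $k$ with $K_0+2^{|N|^{K_0}}\le k\le\infty$, then there is a Hadamard system of depth $K_0$.
\end{proposition}

\begin{proof}
Put $K=K_0$. Let $\F_0$ be the set of all states, and let $\F_{i+1}$ be the set of states that split into members of $\F_i$. By induction the sequence is decreasing, and it is constant once two consecutive terms agree. So every member of $\F:=\F_{2^{|N|^K}}$ splits into members of $\F$.

Let $\Lambda$ be a $k$-spectrum. Whenever $t+N^r\Z$ meets $\Lambda$, define the state
\[
A(t,r)=\{a\in\Z:t+N^ra\in\Lambda\}+N^K\Z .
\]
Suppose that $r+K\le k$. By Lemma \ref{lem:local}(b), the class $\Lambda\cap(t+N^r\Z)$ spans
\[
V_{r+K}(t+N^rA(t,r))\otimes H_{(r+K,k]} .
\]
If $r+1+K\le k$, divide this class into its nonempty classes modulo $N^{r+1}$. The corresponding states $A_l=A(t+N^rl,r+1)$ satisfy \eqref{S1} with $A=A(t,r)$, by definition. Comparing spans gives \eqref{eq:S2r}. So $A(t,r)$ splits into the $A_l$.

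By induction on $i$, we get $A(t,r)\in\F_i$ whenever $r+i+K\le k$. In particular every $A(t,0)$ lies in $\F$. Dividing $\Lambda$ into its classes modulo $\Z$ gives \eqref{S3}. There are finitely many classes because $H_K$ is finite-dimensional.
\end{proof}

\subsection{From Hadamard systems to spectra}

Let $\F$ be a Hadamard system of any depth $K$. We choose the frequencies of a spectrum inductively, in the spirit of the periodic zero set method of \cite{DHL,AL}.

A \emph{cell of generation $r$} is a set $C=t+N^rA$ with $t\in\R$ and $A\in\F$. The generation is part of the data. Put
\[
\HH(C)=V_{r+K}(C)\otimes H_{>r+K},
\]
and let $\Pi_C$ be the orthogonal projection onto $\HH(C)$. We use three properties.
\begin{enumerate}
\item[(C1)] $C+N^{r+K}\Z=C$, all points of $C$ are congruent modulo $N^r$, and $e_\lambda\in\HH(C)$ for $\lambda\in C$. In particular, cells with orthogonal spaces are disjoint.
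\item[(C2)] If $f\in H_{r+K}$, then $\Pi_Cf\in V_{r+K}(C)$. If $f\in H_r$ and $\lambda\in C$, then $\|\Pi_Cf\|\le|\ip f{e^{[r]}_\lambda}|$.
\item[(C3)] $C$ can be \emph{subdivided}: there are finitely many cells $C_l\subset C$ of generation $r+1$ with $\HH(C)=\bigoplus_l\HH(C_l)$. Any one prescribed point of $C$ can be made to lie in some $C_l$.
\end{enumerate}
Property (C1) and the first part of (C2) are immediate. The second part of (C2) holds because $\HH(C)\subset e_\lambda^{[r]}\otimes H_{>r}$. For (C3), take $C_l=t+N^r(l+NA_l)$ and use \eqref{S1} and \eqref{eq:S2r}. We may add any element of $N^{r+K}\Z$ to $t$ without changing $C$. By \eqref{S1}, a suitable choice puts the prescribed point in some $C_l$.

\begin{lemma}\label{lem:capture}
There is $c\in(0,1)$ such that, for every cell $C$ of any generation $r$ and every $w\in V_{r+K}(C)$, some $\lambda\in C$ satisfies $|\ip w{e_\lambda}|\ge c\|w\|$.
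\end{lemma}

\begin{proof}
Let $C=t+N^rA$. Removing the common factor $e_t^{[r]}$ and shifting the digits by $r$ replaces $C$ by the cell $x+A$ of generation $0$, where $x=t/N^r$. By periodicity we may take $x\in[0,|N|^K]$. We may also assume that $w=e_x^{[K]}u$, with $u$ a unit vector of $V_K(A)$. The function
\[
(A,x,u)\longmapsto\sup_{a\in A}|\ip{e_x^{[K]}u}{e_{x+a}}|
\]
is lower semicontinuous on a compact set. So it suffices to show that it never vanishes.

Suppose, then, that $C_0$ has generation $0$, and that a unit vector $w\in V_K(C_0)$ is orthogonal to all $e_\lambda$, $\lambda\in C_0$. Subdivide $C_0$ repeatedly to obtain a tree of cells. Let $z$ be the number of zeros of $\widehat\mu$ in $[0,1)$. It is finite because $\widehat\mu$ is entire and $\widehat\mu(0)=1$.

Let $C$ be a cell of generation $r$ in the tree with $\Pi_Cw\ne0$. By (C2), some $\lambda\in C$ has $\ip w{e_\lambda^{[r+K]}}\ne0$. By (C1) we may assume that $\lambda/N^{r+K}\in[0,1)$. Since $\lambda\in C_0$,
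\[
0=|\ip w{e_\lambda}|=|\ip w{e_\lambda^{[r+K]}}|\,|\widehat\mu(\lambda/N^{r+K})| ,
\]
so $\lambda/N^{r+K}$ is one of the $z$ zeros. The cells of one generation are disjoint, so at most $z$ of them have $\Pi_Cw\ne0$. The squared norms of these projections sum to $1$. Hence $z\ge1$, and every generation contains a cell with $\|\Pi_Cw\|\ge z^{-1/2}$. The ancestors of such a cell satisfy the same inequality. By K\"onig's lemma, it holds along an infinite branch $C_0\supset C_1\supset\cdots$.

Pick $\lambda_r\in C_r$. Then $\lambda_r\equiv\lambda_j\pmod{N^j}$ for $j\le r$. For $r\ge K$, (C2) gives
\begin{equation}\label{eq:branch}
z^{-1/2}\le|\ip w{e^{[r]}_{\lambda_r}}|\le\prod_{K<j\le r}|m(\lambda_j/N^j)| .
\end{equation}
Therefore $|m(\lambda_j/N^j)|\to1$. Let $y_j\in[-\frac12,\frac12)$ be congruent to $\lambda_j/N^j$ modulo $1$. Since $|m|=1$ only on $\Z$, we have $y_j\to0$. Also $Ny_{j+1}\equiv y_j\pmod1$, so $Ny_{j+1}=y_j$ for large $j$. Thus $N^jy_j$ is eventually equal to a real number $\lambda$, and $\lambda\equiv\lambda_j\pmod{N^j}$ for large $j$. By (C1), $\lambda\in C_0$. But \eqref{eq:branch} gives
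\[
|\ip w{e_\lambda}|=\lim_{r\to\infty}|\ip w{e^{[r]}_{\lambda_r}}|\ge z^{-1/2},
\]
a contradiction.
\end{proof}

\begin{proposition}\label{prop:suf}
If there is a Hadamard system, then $\mu_{N,D}$ is spectral.
\end{proposition}

\begin{proof}
A \emph{configuration} consists of finitely many cells of one generation with $H=\bigoplus\HH(C)$, together with a subset $F$ of their union that has at most one point in each cell. By (C1), the family $(e_\lambda)_{\lambda\in F}$ is then orthonormal. Condition \eqref{S3} provides a configuration with $F=\emptyset$. By (C3), we can raise the generation of any configuration without changing $F$.

Let $f$ depend on finitely many digits, and suppose that
\[
\delta_f(F):=\|f\|^2-\sum_{\lambda\in F}|\ip f{e_\lambda}|^2>0 .
\]
Pass to a generation $r$ with $f\in H_r$. By (C2), the cell containing a point $\lambda\in F$ has $\|\Pi_Cf\|\le|\ip f{e_\lambda^{[r]}}|$, and this bound tends to $|\ip f{e_\lambda}|$ as $r\to\infty$. So for large $r$,
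\[
\sum_{C\cap F=\emptyset}\|\Pi_Cf\|^2\ge\tfrac12\delta_f(F).
\]
In each cell that misses $F$, use (C2) and Lemma \ref{lem:capture} to choose $\lambda$ with
\[
|\ip f{e_\lambda}|=|\ip{\Pi_Cf}{e_\lambda}|\ge c\|\Pi_Cf\| .
\]
Adding these points gives a configuration with $F'\supset F$ and $\delta_f(F')\le(1-c^2/2)\delta_f(F)$.

Choose a countable dense subset of $H$ consisting of functions of finitely many digits. Repeat the step along a sequence in which each of these functions occurs infinitely often, doing nothing when $\delta_f(F)=0$. The union $\Lambda$ of the increasing sets $F$ gives an orthonormal family that satisfies Parseval's identity on a dense set. So $\Lambda$ is a spectrum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Propositions \ref{prop:nec} and \ref{prop:suf} give the equivalences and the assertion about $D_k$. It remains to prove decidability.

The numbers $e(\theta)$, $\theta\in\Theta$, are the roots of modulus one of $\sum_{d\in D}z^d$. So $\kappa$ can be found by testing \eqref{eq:kappa} for $\kappa=1,2,\dots$, in exact arithmetic with algebraic numbers. Put $K=K_0$. The family $\F$ in the proof of Proposition \ref{prop:nec} is computed by linear algebra over a cyclotomic field, and it contains every Hadamard system of depth $K$. So we need only test \eqref{S3} for this family.

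In \eqref{S3} we have $s\le n^K$. Multiplying by $e^{[K]}_{-t_1}$, we may assume that $t_1=0$. Orthogonality to the first summand then forces $t_i\in\Z+\bigcup_{j\le K}N^jm^{-1}(0)$ for $i>1$. Modulo $N^K$ this leaves finitely many candidates, and all the vectors involved have algebraic entries.
\end{proof}

\subsection{Consequences}

\begin{remark}\label{rem:contains}
We check that Corollary \ref{cor:finite} contains the earlier sufficient conditions.

For the sets \eqref{eq:DJ}, $D_k$ is a sum of sets $a^jC_{j\bmod s}$ over distinct exponents $j$. The corresponding sum of the sets $a^{-j-1}L_{j\bmod s}$ is a spectrum: two choices of summands are orthogonal on the factor with the largest $j$ at which they differ. The hypothesis $\gcd C_0=1$ is not needed.

For the sets \eqref{eq:PF}, the elements of $D_k$ are
\[
a_0+N(b_0+a_1)+\dots+N^{k-1}(b_{k-2}+a_{k-1})+N^kb_{k-1},\qquad a_i\in A,\ b_i\in B_{a_i}.
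\]
Put $L^0=L_1$, $L^k=L_2$, and $L^i=L_1\oplus L_2$ for $0<i<k$. Given the earlier coefficients, the coefficient of $N^i$ runs over a set that forms a Hadamard triple with $L^i$. Hence $\sum_iN^{-i-1}L^i$ is a spectrum. Indeed, if $i$ is the largest index at which two choices differ, then the later coefficients do not affect the phase, and the sum over the coefficient of $N^i$ vanishes.

In both cases we obtain $n^k$ orthogonal exponentials, which also shows that $\#D_k=n^k$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{cor:pp}]
For $a\in I$, the cyclotomic polynomial $\Phi_{p^a}$ divides $\sum_dz^{d-\min D}$, and $\Phi_{p^a}(1)=p$. Hence $n\ge p^{\#I}\ge p^c$.

Suppose that $n=p^c$. Then $\#I=c$, and the elements of $I$ are distinct modulo $\alpha$. Consider the $n^k$ numbers
\[
\sum_{a\in I}\ \sum_{0\le i<k}b_{a,i}\,p^{-a-i\alpha},\qquad0\le b_{a,i}<p .
\]
A difference $\gamma$ of two of them has denominator $p^{a+i\alpha}$ for some $a\in I$ and $i<k$, so $m(N^i\gamma)=0$. Thus $D_k$ has $n^k$ elements and is spectral for all $k$, and Corollary \ref{cor:finite} applies.

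Conversely, let $\Lambda\ni0$ be a spectrum, and put $\Gamma=\Lambda\cap\Z$. By Lemma \ref{lem:local}(b), $V_k(\Gamma)$ contains $V_{K_0}(\Gamma)\otimes H_{(K_0,k]}$ for finite $k\ge K_0$. So $\Gamma$ meets at least $n^{k-K_0}$ classes modulo $N^k$. Every nonzero $y\in\Gamma-\Gamma$ satisfies $m(y/N^j)=0$ for some $j$, so its $p$-adic valuation is $j\alpha-a$ with $a\in I$. At most $kc$ such valuations are less than $k\alpha$. The base-$p$ digits in these positions distinguish the classes of $\Gamma$ modulo $N^k$, so there are at most $p^{kc}$ classes. Letting $k\to\infty$ gives $n\le p^c$.
\end{proof}

\section{Proof of Theorem \ref{thm:C}}

The construction shifts fibres of a grid, as in Szab\'o's factorizations of abelian groups \cite{Sz}. Here one of the shifts is long enough to interfere with the adjacent scale. We write $\ord_\ell$ for the $\ell$-adic valuation.

\subsection{The digits}

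Let $\mathcal P=\{2,3,5,7\}$ and $N=210^2$. Let $Q$ be the set of the $210$ integer vectors $x=(x_2,x_3,x_5,x_7)$ with $0\le x_\ell<\ell$. Define subsets of $Q$ by
\begin{align*}
R_2&=\{x_3=x_5=0\},&R_3&=\{x_5=1,\ x_7=0\},\\
R_5&=\{x_3=x_7=1\},&R_7&=\{x_2=x_3=x_5=0\}.
\end{align*}
The sets $R_2,R_3,R_5$ are pairwise disjoint, and $0\in R_7\subset R_2$. Let $\varepsilon_\ell$ be the indicator of $R_\ell$. Put $c_2=3$ and $c_3=c_5=c_7=1$. For $x\in Q$, let $d(x)\in[0,210^5)$ be the integer with
\begin{equation}\label{eq:digits}
d(x)\equiv\varepsilon_\ell(x)+\ell^{c_\ell}x_\ell+\ell^4\,\mathbf 1_{\{x=0\}}\pmod{\ell^5}\qquad\text{for all }\ell\in\mathcal P .
\end{equation}
Set $D=d(Q)$.

Say that $\ell$ \emph{separates} $x,y\in Q$ if $x_\ell\ne y_\ell$ and $\varepsilon_\ell(x)=\varepsilon_\ell(y)$. In that case $\ord_\ell(d(x)-d(y))=c_\ell$.

\begin{lemma}\label{lem:sep}
Let $x,y\in Q$ be distinct.
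\begin{enumerate}
\item[(a)] If $\varepsilon_2(x)\ne\varepsilon_2(y)$, then $3$ or $5$ separates $x,y$.
\item[(b)] If none of $3,5,7$ separates $x,y$, then $2$ does, and $d(x)\equiv d(y)\pmod{15^4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $x\in R_2$ and $y\notin R_2$. If $y\in R_3$, then $5$ separates. If $y\in R_5$, then $3$ separates. Otherwise $\varepsilon_3$ and $\varepsilon_5$ vanish at both points, and $(y_3,y_5)\ne(0,0)=(x_3,x_5)$.

(b) By (a), $\varepsilon_2(x)=\varepsilon_2(y)$. It suffices to show that $x_2\ne y_2$ and that the two points agree in $x_3,x_5,\varepsilon_3,\varepsilon_5$.

If both points lie in $R_2$, the agreement is clear. If moreover $x_2=y_2$, then $7$ would separate them.

If neither lies in $R_2$, then $\varepsilon_7$ vanishes at both, so $x_7=y_7$. If $x_7=0$, then $\varepsilon_5$ vanishes at both, and we obtain in turn $x_5=y_5$, $\varepsilon_3(x)=\varepsilon_3(y)$ and $x_3=y_3$. If $x_7\ne0$, then $\varepsilon_3$ vanishes at both, and we obtain in turn $x_3=y_3$, $\varepsilon_5(x)=\varepsilon_5(y)$ and $x_5=y_5$. In either case $x\ne y$ forces $x_2\ne y_2$.
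\end{proof}

\subsection{Spectrality}

Fix $k\ge1$, and put $J_\ell=\{c_\ell+2i:0\le i<k\}$.

\begin{lemma}\label{lem:val}
If $(x^0,\dots,x^{k-1})$ and $(y^0,\dots,y^{k-1})$ are distinct elements of $Q^k$, then $\Delta=\sum_iN^i(d(x^i)-d(y^i))$ satisfies $\ord_\ell\Delta\in J_\ell$ for some $\ell\in\mathcal P$.
\end{lemma}

\begin{proof}
Let $i$ be the first index with $x^i\ne y^i$. Write $\Delta=N^i(\delta+N\delta'+N^2z)$, where $z\in\Z$, $\delta=d(x^i)-d(y^i)$ and $\delta'=d(x^{i+1})-d(y^{i+1})$. If $i=k-1$, take $\delta'=0$.

If an odd $\ell$ separates $x^i,y^i$, then $\ord_\ell\Delta=2i+1\in J_\ell$. Otherwise Lemma \ref{lem:sep}(b) gives $\ord_2\delta=3$ and $15^4\mid\delta$. If $i=k-1$ or $\varepsilon_2(x^{i+1})=\varepsilon_2(y^{i+1})$, then $8\mid\delta'$, and $\ord_2\Delta=2i+3\in J_2$. In the remaining case, Lemma \ref{lem:sep}(a) gives $\ell\in\{3,5\}$ with $\ord_\ell\delta'=1$. Then $\ord_\ell\Delta=2(i+1)+1\in J_\ell$.
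\end{proof}

In particular $\#D_k=210^k$. As in \cite{La}, consider the $210^k$ frequencies
\[
\gamma=\sum_{\ell\in\mathcal P}\sum_{j\in J_\ell}b_{\ell,j}\,\ell^{-j-1},\qquad0\le b_{\ell,j}<\ell .
\]
For every nonzero $\Delta\in D_k-D_k$, Lemma \ref{lem:val} gives
\[
\sum_\gamma e(\gamma\Delta)=\prod_{\ell\in\mathcal P}\prod_{j\in J_\ell}\sum_{b=0}^{\ell-1}e(b\Delta/\ell^{j+1})=0 .
\]
So the square matrix $(e(\gamma\xi))_{\xi\in D_k,\,\gamma}$ has orthogonal rows of equal norm, hence orthogonal columns. Thus every $D_k$ is spectral. By Corollary \ref{cor:finite}, $\mu_{N,D}$ is spectral.

\subsection{Failure of product form}

For a positive divisor $g$ of $N^k$, put
\[
h_k(g)=\prod_{\ell\in\mathcal P}\ell^{\#\{j\in J_\ell\,:\,j<\ord_\ell g\}} .
\]
We show that for $g>1$ the set $D_k$ meets more than $h_k(g)$ classes modulo $g$, but carries at most $h_k(g)$ orthogonal characters of $\Z/g\Z$.

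\begin{lemma}\label{lem:many}
If $g>1$ and $g\mid N^k$, then $D_k$ meets more than $h_k(g)$ classes modulo $g$.
\end{lemma}

\begin{proof}
Send $\xi=\sum_iN^id(x^i)\in D_k$ to the list of its base-$\ell$ digits in the positions $j\in J_\ell$, for all $\ell\in\mathcal P$. By Lemma \ref{lem:val} this map is injective. By counting, every list occurs.

The base-$\ell$ digit of $\xi$ in position $0$ is $\varepsilon_\ell(x^0)$, and the one in position $c_\ell$ is $x^0_\ell$. This is clear for odd $\ell$. For $\ell=2$ it follows from $N\equiv4\pmod{16}$, which gives
\[
\xi\equiv\varepsilon_2(x^0)+4\varepsilon_2(x^1)+8x_2^0\pmod{16},
\]
with the middle term absent if $k=1$.

We use induction on $k$. Let $T=\{\ell\in\mathcal P:\ord_\ell g>c_\ell\}$.

\emph{Case $T=\mathcal P$.} Then $16\mid g$, so $k\ge2$. Also $N\mid g$ and $g/N>1$. The class of $\xi$ modulo $g$ determines $x^0$. For fixed $x^0$, it corresponds bijectively to the class of $(\xi-d(x^0))/N\in D_{k-1}$ modulo $g/N$. By induction, the number of classes exceeds $210\,h_{k-1}(g/N)=h_k(g)$.

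\emph{Case $T\ne\mathcal P$.} Call the digits in the positions $j\in J_\ell$ with $j<\ord_\ell g$ \emph{visible}. They are determined by $\xi\bmod g$, and they take $h_k(g)$ joint values. If the lemma fails, they therefore determine $\xi\bmod g$.

Since every list occurs, we can change the coordinates $x^0_\ell$ with $\ell\notin T$ arbitrarily without changing any visible digit. So for each prime $\ell\mid g$, the function $\varepsilon_\ell(x^0)=\xi\bmod\ell$ depends only on the coordinates of $x^0$ indexed by $T$. By the definition of the sets $R_\ell$,
\begin{align*}
2\mid g&\Rightarrow3,5\in T,&3\mid g&\Rightarrow5,7\in T,\\
5\mid g&\Rightarrow3,7\in T,&7\mid g&\Rightarrow2,3,5\in T.
\end{align*}
Every element of $T$ divides $g$, and $g>1$. These implications force $T=\mathcal P$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:zeros}
Let $\zeta$ be a root of unity of order $M=\prod_{\ell\in\mathcal P}\ell^{a_\ell}$. If $\sum_{d\in D}\zeta^d=0$, then $a_\ell=c_\ell+1$ for some $\ell$.
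\end{lemma}

\begin{proof}
Let $M'=M/\prod_{\ell\mid M}\ell$, where the product is over primes. The degree of $\Q(\zeta)$ over $\Q(\zeta^{M'})$ is $M'$, so $1,\zeta,\dots,\zeta^{M'-1}$ are linearly independent over $\Q(\zeta^{M'})$. Hence the sum of $\zeta^d$ over each class of $D$ modulo $M'$ vanishes. By \eqref{eq:digits}, $d(0)$ is alone in its class modulo $\ell^5$, for each $\ell\in\mathcal P$. Therefore every $a_\ell$ is at most $5$.

Suppose that $a_\ell\ne c_\ell+1$ for all $\ell$. Let $x^*=(0,2,2,2)$, which lies in no $R_\ell$, and put
\[
Y=\{x\in Q:x_\ell=x^*_\ell\text{ whenever }a_\ell\ge c_\ell+2\}.
\]
If $d(x)\equiv d(x^*)\pmod{M'}$, then $x\in Y$, because $d(x)\bmod\ell^{c_\ell+1}$ determines $x_\ell$. Conversely, let $x\in Y\setminus(R_2\cup R_3\cup R_5)$. Then $d(x)\equiv d(x^*)$ modulo $\ell^5$ when $a_\ell\ge c_\ell+2$, and modulo $\ell^{c_\ell}$ when $a_\ell\le c_\ell$. So $d(x)\equiv d(x^*)\pmod M$.

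Each of $R_2,R_3,R_5$ prescribes values different from $2$ for two of the coordinates $x_3,x_5,x_7$. So it meets $Y$ only if both coordinates are free in $Y$. Together these sets therefore occupy a fraction at most $\frac1{15}+\frac1{35}+\frac1{21}=\frac17$ of $Y$. It follows that the sum over the class of $d(x^*)$ modulo $M'$ has modulus at least $(\frac67-\frac17)\#Y>0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:few}
Let $g\mid N^k$ and $S\subset\{0,\dots,g-1\}$. If the functions $e(s\xi/g)$, $s\in S$, are pairwise orthogonal on $D_k$, then $\#S\le h_k(g)$.
\end{lemma}

\begin{proof}
Let $s,s'\in S$ be distinct. Then $m(N^i(s-s')/g)=0$ for some $0\le i<k$. By Lemma \ref{lem:zeros}, there is $\ell\in\mathcal P$ with
\[
\ord_\ell(s-s')=\ord_\ell g-j-1,\qquad\text{where }j=c_\ell+2i\in J_\ell .
\]
In particular $j<\ord_\ell g$. So the elements of $S$ are distinguished by their base-$\ell$ digits in the positions $\ord_\ell g-j-1$, where $\ell\in\mathcal P$, $j\in J_\ell$ and $j<\ord_\ell g$. These digits take at most $h_k(g)$ joint values.
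\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{thm:C}]
Suppose that $D'=\alpha D_k+\beta\subset\Z$ is of product form in base $N^k$. Then
\begin{equation}\label{eq:stage}
D'=\bigcup_{a\in A}(a+N^kB_a),
\end{equation}
where $(N^k,A,L)$ is a Hadamard triple and the sets $B_a\subset\Z$ all have the same size. If $A=\{a\}$, then $B_a$ is itself an affine image of $D_k$ and belongs to a Hadamard triple. In that case we replace both $D'$ and $A$ by $B_a$, take $L=L_2$, and take all the new sets $B_a$ to be $\{0\}$. So we may assume \eqref{eq:stage} with $\#A\ge2$.

Since $\alpha(D_k-D_k)\subset\Z$, the number $\alpha$ is rational. No $\varepsilon_\ell$ is constant, so for each $\ell\in\mathcal P$ the set $D_k-D_k$ contains an integer not divisible by $\ell$. Hence the denominator of $\alpha$ is coprime to $N$. So there is an integer $u$ with
\[
\alpha\Delta\equiv u\Delta\pmod{N^k}\qquad\text{for all }\Delta\in D_k-D_k .
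\]
Put $g=N^k/\gcd(u,N^k)$. The elements of $A$ are incongruent modulo $N^k$, so $D_k$ meets exactly $\#A$ classes modulo $g$. Thus $g>1$, and Lemma \ref{lem:many} gives $\#A>h_k(g)$.

On the other hand, the sets $B_a$ have the same size, so the frequencies $l/N^k$, $l\in L$, are pairwise orthogonal on $D'$. Therefore the frequencies $ul/N^k\in g^{-1}\Z$, $l\in L$, are pairwise orthogonal on $D_k$. Lemma \ref{lem:few} gives $\#A=\#L\le h_k(g)$, a contradiction.
\end{proof}

\end{document}
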